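\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}
\title{Large fluctuations of primes in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantity $\psi(x+h)-\psi(x)-h$ is conjectured to be normally distributed
with variance $h\log(x/h)$. We prove, with no hypothesis, that when
$h=x^\theta$ and $\theta$ is small it deviates in both directions by
$\gg(\log 1/\theta)^{1/2}$ standard deviations. Previously a two-sided
deviation of almost half a standard deviation was known, on the Generalized
Riemann Hypothesis. We also obtain unconditional lower bounds for all even
moments, and large deviations in arithmetic progressions to individual moduli.
Finally we show, on the Riemann Hypothesis, that the normal law does not extend
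to all $h=o(x)$.
\end{abstract}
\maketitle

\section{Introduction}

Montgomery \& Soundararajan \cite{MS} conjectured that if
$(\log N)^{1+\delta}\le H\le N^{1-\delta}$, then the numbers $\psi(n+H)-\psi(n)$
with $n\le N$ follow a normal law of mean $H$ and variance $H\log(N/H)$. In terms
of moments, their conjecture is that
\[
M_K(N;H)=\sum_{n=1}^N\big(\psi(n+H)-\psi(n)-H\big)^K
=(\mu_K+o(1))N\Big(H\log\frac NH\Big)^{K/2},\tag{1}
\]
where $\mu_K$ is the $K$th Gaussian moment. For $H=N^{o(1)}$ they derived this
from a strong form of the prime $k$-tuple conjecture.

A normal law predicts, at the least, that deviations of any given number of
standard deviations occur on both sides of the mean. Unconditional results on
such large deviations have been confined to the two ends of the range of $H$.
For very short intervals there is the method of Maier \cite{Ma}, developed in
\cite{HM}, \cite{FGHM} and \cite{GS}. It gives fluctuations of size
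$H^{1-\beta+o(1)}$ when $H=\exp((\log N)^\beta)$ and $0<\beta<1/2$, and so its
gain over $H^{1/2}$ disappears at $\beta=1/2$. For very long intervals, with $N/H$
at most a power of $\log N$, de la Bret\`eche \& Fiorilli \cite{BF} obtained large
values from the zeros of the zeta function. In between, the strongest two-sided
result that we know is due to Goldston \& Y{\i}ld{\i}r{\i}m \cite{GY2}. Assuming
the Generalized Riemann Hypothesis (GRH), they showed that if
$(\log N)^{14}\ll H=N^\theta\ll N^{1/7-\varepsilon}$, then for each sign there is
an $n\in(N,2N]$ with
\[
\pm\big(\psi(n+H)-\psi(n)-H\big)>
\big(\tfrac12\sqrt{1-5\theta}-\varepsilon\big)(H\log N)^{1/2}.\tag{2}
\]

Our main object is to dispense with GRH when $\theta$ is small, and to replace the
constant in (2) by one that tends to infinity as $\theta\to0$. It costs little to
treat arithmetic progressions at the same time, so we put
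\[
S(n)=\sum_{d=1}^H\Lambda(n+dq),\qquad
\sigma=\Big(\frac q{\phi(q)}H\log N\Big)^{1/2}.
\]
Short intervals correspond to $q=1$. We look for deviations of size $V\sigma$,
where $V\ge1$, and we suppose that $H$ is an integer and that
\[
N\ge16,\qquad (\log N)^A\le H\le N^{1/A},\qquad A=\exp(CV^2),\tag{3}
\]
with $C$ a large constant.

We first solve a corresponding problem for reduced residues. Let $M$ be
squarefree, and let $\E$ denote the mean over $n\pmod M$. We say that a function
on the integers has \emph{level $D$} if it is a sum of at most $D$ functions, each
of which is bounded by $1$ in absolute value and has a period $r\mid M$ with
$r\le D$. A product of functions of levels $D$ and $D'$ has level $DD'$.

\begin{theorem}
Let $0<\eta\le1/100$, and suppose that {\rm(3)} holds with $C$ sufficiently large
in terms of $\eta$. Let $1\le q\le N$, let $p_0$ be a prime, and let $M$ be the
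product of the primes $p\le N$ that do not divide $p_0q$. For each choice of sign
there are real functions $w$ and $W$ of level $N^\eta$ such that
\[
0\le W\le2,\qquad \E w^8\le e^A,\qquad |\E(w^2-W)|\le H^{-2},\tag{4}
\]
and such that
\[
\pm\frac{qM}{\phi(qM)}\sum_{d=1}^H
\E\Big(B_d(n+dq)\big(w(n)^2-W(n)\big)\Big)\ge5V\sigma\tag{5}
\]
whenever the $B_d=\sum_{\chi\,({\rm mod}\,M)}b_d(\chi)\chi$ are real-valued
functions with
\[
|b_d(\chi_0)-1|+\sum_{\chi\ne\chi_0}|b_d(\chi)|\le\tfrac12.\tag{6}
\]
\end{theorem}

The effect detected in (5) has relative size about $H^{-1/2}$, yet (6) allows
relative errors as large as $1/2$. Information of this quality about the primes
is available unconditionally, and so we obtain our main result. We write $x_+$
for $\max(x,0)$.

\begin{theorem}
There are absolute constants $C,\eta>0$ with the following property. Suppose that
{\rm(3)} holds and that $q\ge1$. Let $\mathcal I$ be a set of $Y\ge N^{1-\eta}$
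consecutive integers such that $1\le n+dq\le N$ for all $n\in\mathcal I$ and
$1\le d\le H$. Put $\mathcal N=\{n\in\mathcal I:(n,q)=1\}$, and let $\overline S$
be the mean of $S(n)$ over $\mathcal N$. Then for each choice of sign,
\[
\bigg(\frac1{|\mathcal N|}\sum_{n\in\mathcal N}
\big(\pm(S(n)-\overline S)-V\sigma\big)_+^{4/3}\bigg)^{3/4}\ge e^{-A}\sigma.\tag{7}
\]
In particular, each of the inequalities $S(n)>\overline S+V\sigma$ and
$S(n)<\overline S-V\sigma$ has a solution $n\in\mathcal N$.
\end{theorem}

The largest value of $A$ permitted in (3) is
\[
A(N,H)=\min\Big(\frac{\log H}{\log\log N},\frac{\log N}{\log H}\Big),
\]
so $V$ may be taken of order $(\log A(N,H))^{1/2}$ once $A(N,H)\ge e^C$. In the
following corollaries, all of which are unconditional, $c$, $\theta_0$ and $A_0$
are positive absolute constants.

\begin{corollary}
If $0<\theta<\theta_0$, then for each choice of sign
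\[
\limsup_{x\to\infty}\ \pm\frac{\psi(x+x^\theta)-\psi(x)-x^\theta}
{(x^\theta\log x)^{1/2}}\ge c\Big(\log\frac1\theta\Big)^{1/2}.
\]
If $0<\beta<1$ is fixed and $h=\exp((\log x)^\beta)$, then
\[
\psi(x+h)-\psi(x)-h=\Omega_\pm\big((h\log x\log\log x)^{1/2}\big).
\]
\end{corollary}

\begin{corollary}
If $N\ge16$ and $A(N,H)\ge A_0$, then for every even $K\ge2$,
\[
M_K(N;H)\ge N(cH\log N)^{K/2}\big(\log\min(K,A(N,H))\big)^{K/2}.
\]
\end{corollary}

\begin{corollary}
If $x\ge16$ and $A(x,x/q)\ge A_0$, then for each choice of sign there is a
reduced residue $a\pmod q$ such that
\[
\pm\Big(\psi(x;q,a)-\frac{\psi(x)}{\phi(q)}\Big)\ge
c\Big(\frac{x\log x}{\phi(q)}\log A(x,x/q)\Big)^{1/2}.
\]
\end{corollary}

Thus every even moment is at least of the order predicted by (1), for $H$ up to a
fixed power of $N$. For the variance, lower bounds of the right order were known
on GRH for $H\le N^{1/3-\varepsilon}$, and unconditionally for $H$ up to a power
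of $\log N$; see \cite{GY1}, and \cite{FG} for progressions.

Theorem 2 also bears on the frequency of large deviations. If the mean square of
$S-\overline S$ over $\mathcal N$ is at most $B\sigma^2$, then by (7) and
H\"older's inequality each of the two inequalities in Theorem 2 holds for at least
$B^{-2}e^{-4A}|\mathcal N|$ values of $n$. Hence, in the range (3), the single case
$K=2$ of (1) implies that a positive proportion of intervals deviate by $V$
standard deviations in each direction.

These results fall short of the normal law. For fixed $\theta$ we reach only a
bounded number of standard deviations, and the proportion just mentioned is
doubly exponentially small in $V^2$. We have not computed $\theta_0$, and do not
claim the whole range of (2).

Montgomery \& Soundararajan asked whether the normal law might persist for all
$H=o(N)$. On the Riemann Hypothesis (RH) the answer is no.

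\begin{theorem}
Assume RH. There is a sequence of real pairs $N,H$ with $N\to\infty$ and
$N/H=(\log\log N)^{1+o(1)}$ such that, for every $\varepsilon>0$, the set of
$x\in[0,N]$ with
\[
|\psi(x+H)-\psi(x)-H|>\varepsilon\big(H\log(N/H)\big)^{1/2}
\]
has measure $o(N)$.
\end{theorem}

The proof of Theorem 3 uses Littlewood's device of aligning the zeros by
Dirichlet's theorem. Fiorilli \& Martin \cite{FM} found a failure of Hooley's
conjecture on progressions at the corresponding scale.

The idea of testing the primes against a square built from short divisor sums
comes from \cite{GY2}, where the quantity squared is linear in these sums. Our
$w$ has high degree, and is a version of the multidimensional sieve of Maynard
\cite{May} and Tao. Roughly, the moduli between $R^{1/2}$ and $R$ account for a
variance of order $H\log R$, and a weight of degree $\ell$ in them moves the mean
by $(\ell H\log R)^{1/2}$ while using up a factor $R^\ell$ of the level. Sharing
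the level equally among $J$ such ranges moves the mean by $(JH\log N)^{1/2}$, and
there is room for $J\asymp\log(1/\theta)$ ranges. The function $W$ is a conditional
mean of $w^2$ given the residues of $n$ to small primes, and subtracting it is
what makes (6) sufficient. The use of Gallagher's prime number theorem \cite{Ga}
in such problems goes back to Maier, and we avoid the exceptional character by
discarding one prime, as in \cite{FMT}.

\section{Proof of Theorem 1}

In this section implicit constants depend at most on $\eta$. Put $L=\log N$,
$J=\lceil C_1V^2\rceil$ and $k=2^J-1$, where $C_1=C_1(\eta)\ge1$ will be chosen at
the end. We take $C$ large in terms of $C_1$. Then $A$ is as large as we please,
and since $H\ge L^A\ge e^A$ we may assume that
\[
2^J\le A^{1/3},\qquad L^{50}\le H^{1/100},\qquad
(16k)^{8k}\le e^{A/100}\le H^{1/100}.\tag{8}
\]
Let $y=H^{c_0}$, where $c_0\le1/100$ is a small positive absolute constant, and
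let $z=H^{10}$. Let $P_0$ be the product of the primes $p\mid M$ with $p\le y$, and
$P_1$ the product of those with $p>z$. Our weights will not depend on the
remaining prime factors of $M$. Put $s(n)=P_0/\phi(P_0)$ if $(n,P_0)=1$, and
$s(n)=0$ otherwise.

We need three lemmas.

\begin{lemma}
There are real numbers $\lambda_e$, supported on $e\mid P_0$, $e\le y$, with
$\lambda_1=1$ and $|\lambda_e|\le1$, and a number $G$ with
$(\phi(q)/q)\log H\ll G\ll\log H$, such that $\nu(n)=\sum_{e\mid n}\lambda_e$ has
the following property. For every integer $n$ and every set $I$ of at least
$H^{99/100}$ consecutive integers,
\[
\sum_{d\in I}\nu(n+dq)^2=\frac{|I|}G+O(y^2),\qquad
\sum_{d\in I}s(n+dq)\gg|I|.\tag{9}
\]
\end{lemma}

\begin{proof}
If $e\mid P_0$, then $e\mid n+dq$ for $|I|/e+O(1)$ values of $d\in I$. We take
Selberg's weights \cite[Chapter 3]{HR}, for which
\[
\sum_{e,e'}\frac{\lambda_e\lambda_{e'}}{[e,e']}=\frac1G,\qquad
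G=\sum_{\substack{e\le y\\(e,p_0q)=1}}\frac{\mu(e)^2}{\phi(e)}
\ge\frac{\phi(p_0q)}{p_0q}\log y .
\]
This gives the first estimate and the bounds for $G$. The second estimate is the
fundamental lemma of the sieve \cite[Theorem 2.5]{HR}, provided that $c_0$ is
small enough.
\end{proof}

Put $R_j=N^{\eta/(J2^{j+1})}$, so that $R_{j+1}=R_j^{1/2}$. For $0\le j<J$ let
\[
\mathcal R_j=\{r\mid P_1:R_{j+1}<r\le R_j\},\qquad
v_j=\sum_{r\in\mathcal R_j}\ \prod_{p\mid r}\frac1{p-H}.
\]

\begin{lemma}
We have $1\le v_j\ll L$ and $v_j\gg L/(J2^j\log H)$.
\end{lemma}

\begin{proof}
If $z^2\le t\le N$, then the number of $r\le t$ with no prime factor $\le z$ is
$\asymp t/\log z$. Of these, $O(tL/z)$ fail to be squarefree or to be coprime to
$p_0q$. Hence the number of $r\le t$ with $r\mid P_1$ is also $\asymp t/\log z$. By
(3) and (8) we have $\log R_J\ge A^{1/4}\log z$. Partial summation therefore gives
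$v_j\ge\sum_{r\in\mathcal R_j}1/r\gg\log R_j/\log z$, and both lower bounds follow.
Finally, $v_j\le\prod_{p\mid P_1}(1+1/(p-H))\ll L$.
\end{proof}

For $p\mid P_1$ and $1\le d\le H$, put $\xi_{p,d}=1$ if $p\mid n+dq$, and
$\xi_{p,d}=0$ otherwise. We compare this array with an array of independent random
variables, also called $\xi_{p,d}$, that take the value $1$ with probability
$1/(p-H+1)$ and are otherwise $0$. If $F$ is a function of $n\pmod{P_0}$ and of an
array $(\xi_{p,d})$, then $\E^*F$ denotes its expectation over the independent
array, with $n\pmod{P_0}$ held fixed. In $\E F$, the array is the one determined
by $n$.

\begin{lemma}
For any such $F$ we have $\E|F|\le2\E\E^*|F|$ and
\[
\E F=\E\E^*F+O\big(H^{-4}(\E\E^*|F|^2)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the event that for each $p$ at most one of the independent
variables $\xi_{p,d}$ is $1$. Its complement has probability
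$\ll\sum_{p>z}H^2/p^2\ll H^{-8}$. Conditionally on $\mathcal G$ the different primes
remain independent, and for each $p$ and $d$ the event $\xi_{p,d}=1$ is $1/(p-H)$
times as likely as the event $\xi_{p,1}=\dots=\xi_{p,H}=0$. Since $p>H$ and
$p\nmid q$, this is exactly the distribution of the array determined by $n$, which
is independent of $n\pmod{P_0}$. Thus
$\E F=\E\E^*(F1_{\mathcal G})/\E^*1_{\mathcal G}$. The first assertion is now clear,
and the second follows by Cauchy's inequality.
\end{proof}

We turn to the construction of the weights. Put $g_p(d)=-1$ if $\xi_{p,d}=1$ and
$g_p(d)=1/(p-H)$ if $\xi_{p,d}=0$. Then $\E^*g_p(d)=0$ and $\E^*g_p(d)^2=1/(p-H)$.
Hence the functions
\[
f_j(d)=\sum_{r\in\mathcal R_j}\ \prod_{p\mid r}g_p(d)
\]
satisfy
\[
\E^*f_j(d)=0,\qquad \E^*f_j(d)^2=v_j,\qquad
\E^*f_i(d)f_j(d)=0\quad(i\ne j).\tag{10}
\]
Moreover
\[
\E^*f_j(d)^8\le\prod_{p\mid P_1}\E^*(1+|g_p(d)|)^8
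\le\prod_{p\mid P_1}\Big(1+\frac{300}p\Big)\ll L^{300}.
\]

For each $j$ with $0\le j<J$, divide $\{1,\dots,H\}$ into $2^j$ intervals $I$, each
containing at least $H/2^{j+1}$ integers. By (8) we have $|I|\ge H^{99/100}$. We
call a pair $\alpha=(j,I)$ a \emph{block}, and write $d\in\alpha$ when $d\in I$.
There are $k$ blocks, and each $d$ lies in exactly one block for each $j$. For
$d\in\alpha=(j,I)$ put
\[
u_\alpha(d)=\Big(\frac G{v_j|I|}\Big)^{1/2}\nu(n+dq)f_j(d),\qquad
\pi_\alpha(d)=\E^*u_\alpha(d)^2=\frac{G\nu(n+dq)^2}{|I|},
\]
and let both be $0$ when $d\notin\alpha$. Since $|\nu|\le y$, it follows from (8)
and Lemmas 1 and 2 that, for every $n$,
\[
\pi_\alpha(d)\le H^{-1/2},\qquad
\sum_d\pi_\alpha(d)=1+O(H^{-1/2}),\qquad
\big(\E^*u_\alpha(d)^8\big)^{1/8}\le H^{-1/3}.\tag{11}
\]

A \emph{configuration} $\mathbf c$ consists of a set $\mathcal S$ of blocks,
possibly empty, together with distinct integers $d_\alpha\in\alpha$ for
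$\alpha\in\mathcal S$. With the sign chosen as in (5), we define
\[
U_{\mathbf c}=\prod_{\alpha\in\mathcal S}\big(\pm u_\alpha(d_\alpha)\big),\qquad
w=2^{-k/2}\sum_{\mathbf c}U_{\mathbf c},\qquad W=\E^*w^2 .
\]
If two configurations differ, then some $d$ is used by just one of them, or is
used by both with different values of $j$. Variables belonging to different $d$
are independent under $\E^*$, so by (10) the $U_{\mathbf c}$ are orthogonal. Thus
\[
W=2^{-k}\sum_{\mathbf c}\ \prod_{\alpha\in\mathcal S}\pi_\alpha(d_\alpha).
\]
For a given $\mathcal S$ we sum over the $d_\alpha$ one at a time. At most $k$
values are excluded at each step, so (11) gives
\[
\sum_{d_\alpha\ {\rm distinct}}\ \prod_{\alpha\in\mathcal S}\pi_\alpha(d_\alpha)
=1+O(k^2H^{-1/2})=1+O(H^{-1/3}).\tag{12}
\]
This remains true if one prescribed value of $d$ is forbidden. In particular,
$0\le W\le2$.

Next we check the levels. There are at most $(H+1)^k$ configurations. The function
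$u_\alpha(d)$ has level $yR_j$, and $\pi_\alpha(d)$ has level $y^2$. Also
$\prod_{j<J}R_j^{2^j}=N^{\eta/2}$. Hence $w$ and $W$ have level
$H^{2k}N^{\eta/2}$, which is at most $N^\eta$ by (3) and (8).

To bound $\E^*w^8$ we expand the eighth power, and fix the sets
$\mathcal S_1,\dots,\mathcal S_8$, as we may in $2^{8k}$ ways. There are at most $8k$
pairs $(i,\alpha)$ with $\alpha\in\mathcal S_i$. We partition them according to the
value of $d$ assigned to them. There are at most $(8k)^{8k}$ partitions, each part
has at most $8$ members, and the expectation factors over the parts. Thus a given
partition contributes at most
\[
\prod_{\text{parts }\mathcal P}\ \sum_{d=1}^H
\Big|\E^*\prod_{(i,\alpha)\in\mathcal P}u_\alpha(d)\Big| .
\]
By (10), (11) and H\"older's inequality, the sum over $d$ is $0$ if
$|\mathcal P|=1$, at most $2$ if $|\mathcal P|=2$, and at most $1$ if
$|\mathcal P|\ge3$. There are at most $4k$ parts of size $2$, and so
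\[
\E^*w^8\le2^{-4k}2^{8k}(8k)^{8k}2^{4k}=(16k)^{8k}
\le e^{A/100}\le H^{1/100}.\tag{13}
\]
The last two assertions in (4) now follow from Lemma 3.

It remains to prove (5). Let $\Sigma_d$ denote
$(M/\phi(M))\E\big(B_d(n+dq)(w^2-W)\big)$. Consider first a character $\chi$ whose
component at some prime $p>y$ is nonprincipal. Then $\chi(n+dq)$ is orthogonal to
every function that does not depend on $n\pmod p$. If $p\le z$, then $\chi$
contributes nothing to $\Sigma_d$. If $p>z$, let $\widetilde w$ be the function
obtained from $w$ by setting $\xi_{p,1}=\dots=\xi_{p,H}=0$. Neither $\widetilde w$
nor $W$ depends on $n\pmod p$. Also $w=\widetilde w$ unless $n$ lies in one of $H$
classes modulo $p$, whence $\E\widetilde w^4\le2\E w^4$. By Cauchy's inequality,
Lemma 3 and (13),
\[
\frac M{\phi(M)}\big|\E\big(\chi(n+dq)(w^2-W)\big)\big|
\ll L\,\E|w^2-\widetilde w^2|\ll L(H/z)^{1/2}(\E w^4)^{1/2}\ll H^{-4}.
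\]
By (6), these characters contribute $O(H^{-4})$ to $\Sigma_d$ in all.

The remaining characters have conductor dividing $P_0$, and they form a set closed
under conjugation. Put $t(d)=P_1/\phi(P_1)$ if $\xi_{p,d}=0$ for all $p\mid P_1$,
and $t(d)=0$ otherwise. After averaging over $n$ modulo the primes in $(y,z]$, we
see that the contribution of these characters is
\[
\E\big(\beta_d(n)s(n+dq)t(d)(w^2-W)\big),
\]
where $\beta_d$ is a real function of $n\pmod{P_0}$, and $1/2\le\beta_d\le3/2$ by
(6). Since $s(n+dq)t(d)\ll L$, Lemma 3 and (13) give
\[
\Sigma_d=\E\Big(\beta_d(n)s(n+dq)\,\E^*\big(t(d)(w^2-W)\big)\Big)+O(H^{-3}).\tag{14}
\]
We shall show that the inner expectation has the desired sign for every $n$ that
contributes.

Fix $d$, and fix $n\pmod{P_0}$ with $s(n+dq)\ne0$. Then $\nu(n+dq)=1$. On sorting
the configurations by the way in which they use $d$, we find that
\[
w=w_0\pm\sum_{\alpha\ni d}u_\alpha(d)w_\alpha .
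\]
Here $w_0$ is the part of $w$ coming from configurations that do not use $d$, and
$w_\alpha$ is the part coming from those that use neither $d$ nor the block
$\alpha$. These functions do not involve the $\xi_{p,d}$. By orthogonality and (12),
\[
\E^*w_0w_\alpha=\E^*w_\alpha^2=\tfrac12+O(H^{-1/3}),\qquad
\E^*w_0^2=W-\sum_{\alpha\ni d}\pi_\alpha(d)\E^*w_\alpha^2.\tag{15}
\]
If $t(d)\ne0$, then $f_j(d)=v_j$, and so for $d\in\alpha=(j,I)$ we have
\[
u_\alpha(d)=x_\alpha,\qquad\text{where}\quad x_\alpha=(Gv_j/|I|)^{1/2}.
\]
Consequently
\[
\E^*\big(t(d)(w^2-W)\big)
=\kappa\Big(\E^*\Big(w_0\pm\sum_{\alpha\ni d}x_\alpha w_\alpha\Big)^2-W\Big),\tag{16}
\]
where
\[
\kappa=\E^*t(d)=\prod_{p\mid P_1}\frac{p(p-H)}{(p-1)(p-H+1)}=1+O(H/z).
\]
Put $X_d=\sum_{\alpha\ni d}x_\alpha$. By (8) and Lemmas 1 and 2 we have
$X_d\le H^{-1/4}$. Since $v_j\ge1$, we also have
$\sum_{\alpha\ni d}\pi_\alpha(d)\le\sum_{\alpha\ni d}x_\alpha^2\le X_d^2$, and
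$\E^*(\sum_{\alpha\ni d}x_\alpha w_\alpha)^2\le X_d^2$ by (15) and Minkowski's
inequality. On expanding the square in (16) and using (15), we conclude that
\[
\pm\E^*\big(t(d)(w^2-W)\big)=X_d\big(1+O(H^{-1/4})\big)\ge\tfrac12X_d .
\]

We insert this in (14) and sum over $d$, obtaining
\[
\pm\sum_{d=1}^H\Sigma_d\ge
\frac14\sum_\alpha x_\alpha\sum_{d\in\alpha}\E s(n+dq)+O(H^{-2}).
\]
By Lemmas 1 and 2, the term belonging to $\alpha=(j,I)$ is
\[
\gg x_\alpha|I|=(Gv_j|I|)^{1/2}\gg2^{-j}\Big(\frac{\phi(q)HL}{qJ}\Big)^{1/2}.
\]
There are $2^j$ blocks for each of the $J$ values of $j$. Thus the left hand side
of (5) is
\[
\pm\frac q{\phi(q)}\sum_{d=1}^H\Sigma_d\gg J^{1/2}\sigma\ge C_1^{1/2}V\sigma .
\]
The implicit constant depends only on $\eta$, so (5) holds if $C_1$ is large
enough.

\section{Proof of Theorem 2}

We quote Gallagher's prime number theorem \cite[Theorem 7]{Ga} in the following
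form.

\begin{lemma}
There is an absolute constant $\eta\in(0,1/100]$ such that the following holds for
all large $N$, with $P=N^{2\eta}$. If $\mathcal J\subseteq[1,N]$ is a set of
$Y\ge N/P$ consecutive integers, then
\[
\Big|\sum_{p\in\mathcal J}\log p-Y\Big|
+\sum_\chi\Big|\sum_{p\in\mathcal J}\chi(p)\log p\Big|\le\frac Y2 .
\]
Here $\chi$ runs over the primitive characters with conductor in $(1,P]$, with the
omission of at most one character $\widetilde\chi$, which depends only on $N$.
\end{lemma}

Indeed, by the version in Montgomery \& Vaughan \cite[Lemma 4.3]{MV}, there are
absolute constants $c_1,c_2>0$ such that the left hand side is
$\ll Y\exp(-c_1\log N/\log P)$ whenever $\exp((\log N)^{1/2})\le P\le N^{c_2}$.

We fix this $\eta$, and take $C$ large enough for Theorem 1 and so that (3) forces
$N$ to be large. Let $p_0$ be a prime factor of the conductor of $\widetilde\chi$,
or $p_0=2$ if no character is omitted. The hypotheses of Theorem 2 imply that
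$q\le N$, and we let $M$ be as in Theorem 1. For a character $\chi\pmod M$ induced
by the primitive character $\chi^*$, put
\[
b_d(\chi)=\frac1Y\sum_{p\in\mathcal I+dq}\overline{\chi^*(p)}\log p
\]
if the conductor of $\chi$ is at most $P$, and $b_d(\chi)=0$ otherwise. The
functions $B_d=\sum_\chi b_d(\chi)\chi$ are real. Since $p_0\nmid M$, the character
$\widetilde\chi$ does not occur, and so (6) holds by Lemma 4.

Let $\av F$ denote the mean of $F(n)$ over $n\in\mathcal N$.

\begin{lemma}
We have $Y/|\mathcal N|=(1+O(N^{-1/2}))q/\phi(q)$. If $F$ has level $N^{8\eta}$, then
\[
\av F=\E F+O(N^{-1/2}).\tag{17}
\]
If $F$ has level $N^{2\eta}$ and $1\le d\le H$, then
\[
\av{\Lambda(n+dq)F(n)}=\frac Y{|\mathcal N|}\,\frac M{\phi(M)}
\E\big(B_d(n+dq)F(n)\big)+O(N^{-1/3}).\tag{18}
\]
\end{lemma}

\begin{proof}
If $r\mid M$, then $(r,q)=1$, and each class modulo $r$ contains
$Y\phi(q)/(qr)+O(2^{\omega(q)})$ members of $\mathcal N$. Since
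$2^{\omega(q)}q/\phi(q)\ll N^\eta$, this gives the first assertion. It also gives
$\av F=\E F+O(D^2N^{2\eta-1})$ for $F$ of level $D$, and hence (17).

For (18), suppose first that $|F|\le1$ and that $F$ has a period $r\mid M$ with
$r\le P$. Put
\[
a(\chi)=\frac M{\phi(M)}\E\big(\chi(n+dq)F(n)\big).
\]
This vanishes unless the conductor of $\chi$ divides $r$, in which case it is the
mean of $\chi^*(m)F(m-dq)$ over the reduced residues $m\pmod r$. Therefore
$F(p-dq)=\sum_\chi a(\chi)\overline{\chi^*(p)}$ for $p\nmid r$. When $p\mid r$, both
sides are $O(r)$. The primes dividing $qr$ and the higher prime powers thus cause
an error $O(N^{1/2})$, and
\[
\sum_{n\in\mathcal N}\Lambda(n+dq)F(n)=Y\sum_\chi a(\chi)b_d(\chi)+O(N^{1/2}).
\]
We divide by $|\mathcal N|\gg N^{1-2\eta}$, and add at most $N^{2\eta}$ such
estimates, to obtain (18).
\end{proof}

Now choose a sign, and let $w$ and $W$ be given by Theorem 1. We apply (18) to
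$w^2$ and to $W$, and sum over $d$. By (5),
\[
\pm\av{S(w^2-W)}\ge5V\sigma\big(1+O(N^{-1/2})\big)+O(HN^{-1/3}).
\]
By (4) and (17) we have $|\av{w^2-W}|\le2H^{-2}$, and trivially
$0\le\overline S\le H\log N$. Hence the function
$\Delta=\pm(S-\overline S)-V\sigma$ satisfies
\[
\av{\Delta(w^2-W)}\ge4V\sigma .
\]
Write $\Delta=\Delta_+-\Delta_-$, where $\Delta_-=(-\Delta)_+$. Since
$\av\Delta=-V\sigma$, we have $\av{\Delta_-}=\av{\Delta_+}+V\sigma$. As $w^2\ge0$ and
$0\le W\le2$, it follows that
\[
4V\sigma\le\av{\Delta_+w^2}+\av{\Delta_-W}\le\av{\Delta_+(w^2+2)}+2V\sigma .
\]
By H\"older's inequality, (4) and (17), we conclude that
\[
2V\sigma\le\av{\Delta_+^{4/3}}^{3/4}\big(\av{w^8}^{1/4}+2\big)
\le e^A\av{\Delta_+^{4/3}}^{3/4}.
\]
This gives (7).

\section{Proofs of the Corollaries}

For Corollary 1, let $h(x)$ be $x^\theta$ or $\exp((\log x)^\beta)$, and put
$Y(x)=x^{1-\eta/2}$. We treat the upper sign, the other being the same. There are
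arbitrarily large real $X$ for which
\[
\psi(X+Y(X))-\psi(X)\ge Y(X).\tag{19}
\]
Otherwise $\psi(x)-x$ would decrease under the map $x\mapsto x+Y(x)$ for all large
$x$. Every large $x$ is reached from a fixed bounded interval by iterating this
map, so $\psi(x)-x$ would be bounded above. This contradicts the classical
estimate $\psi(x)-x=\Omega_\pm(x^{1/2})$; see \cite[Chapter V]{In}.

For such an $X$ we apply Theorem 2 with $q=1$, $N=3X$, $H=\lfloor h(X)\rfloor$, and
with $\mathcal I$ the set of integers in $(X,X+Y(X)]$. We take
$\theta_0\le\min(\eta/2,e^{-C})$. By (19),
\[
\overline S\ge H+O\big(H^2(\log X)/Y(X)\big)\ge H-1 .
\]
Since $h(x)/x$ is decreasing for large $x$, for $n\in\mathcal I$ we have
$0\le h(n)-h(X)\le h(X)Y(X)/X\le1$. Thus
\[
\psi(n+h(n))-\psi(n)-h(n)=S(n)-H+O(\log X).
\]
We choose $V=(C^{-1}\log A(N,H))^{1/2}$. In the first case $A(N,H)\to1/\theta$, and
in the second $\log A(N,H)\gg_\beta\log\log X$. This proves Corollary 1.

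For Corollary 2 we apply Theorem 2 with $q=1$, with $2N$ in place of $N$, and with
$\mathcal I=\{1,\dots,N\}$. Note that $A(2N,H)\ge A(N,H)/2$. Write
$\|F\|_K=\av{|F|^K}^{1/K}$. Since $|\overline S-H|\le\|S-H\|_K$, we have
\[
\big(M_K(N;H)/N\big)^{1/K}=\|S-H\|_K\ge\tfrac12\|S-\overline S\|_K .
\]
Let $A_0\ge2e^C$. If $K<2e^C$, then (7) with $V=1$ gives
$\|S-\overline S\|_K\gg\sigma$, which suffices. Otherwise we choose $V\ge1$ so that
$A=\frac12\min(K,A(N,H))$. Suppose that $\|S-\overline S\|_K\le V\sigma/3$. Since
\[
(S-\overline S-V\sigma)_+^{4/3}\le(V\sigma)^{4/3-K}|S-\overline S|^K,
\]
it would follow from (7) that $e^{-A}\le3^{-3K/4}V\le5^{-A}V$. This is false, as
$V\le A$. Hence $\|S-\overline S\|_K>V\sigma/3$, and Corollary 2 follows.

For Corollary 3 we take $N=x$, $H=\lfloor x/q\rfloor$ and
$\mathcal I=\{1-q,\dots,0\}$. If $A_0$ is large enough, then $Y=q\ge N^{1-\eta}$ and
$A(N,H)\ge A(x,x/q)/2\ge e^C$. We have $\sigma^2\asymp x(\log x)/\phi(q)$, and
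\[
S(n)=\psi(x;q,n)+O(\log x),\qquad
\overline S=\frac{\psi(x)}{\phi(q)}+O(\log x).
\]
These errors are negligible in comparison with $\sigma$, so the result follows from
Theorem 2 with $V=(C^{-1}\log A(N,H))^{1/2}$.

\section{Proof of Theorem 3}

We assume RH, and write the nontrivial zeros of the zeta function as
$\rho=\frac12+i\gamma$. Let $T$ be large, and put $U=T(\log T)^2$. There are
$O(T(\log T)^3)$ zeros with $|\gamma|\le U$. By Dirichlet's theorem on simultaneous
approximation there is a positive integer $m$ with $\log m\ll T(\log T)^4$ such
that, for all these zeros, $me^T\gamma/(2\pi)$ is within $(\log T)^{-2}$ of an
integer. We define $N$ and $H$ by $\log N=me^T$ and $H=N/T$. Then
$T\le\log\log N\ll T(\log T)^4$, so that $N/H$ has the stated size, and
\[
N^{i\gamma}-1\ll(\log T)^{-2}\qquad(|\gamma|\le U).\tag{20}
\]

Fix $0<a<1/2$; implicit constants may now depend on $a$. By the explicit formula,
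for almost all $y\in[a,1]$ we have
\[
\psi(Ny)-Ny=-N^{1/2}\big(Z_0(y)+Z_1(y)+Z_2(y)\big)+O(1),\tag{21}
\]
where
\[
Z_0(y)=\sum_\rho\frac{y^\rho}\rho,\qquad
Z_1(y)=\sum_{|\gamma|\le U}(N^{i\gamma}-1)\frac{y^\rho}\rho,\qquad
Z_2(y)=\sum_{|\gamma|>U}(N^{i\gamma}-1)\frac{y^\rho}\rho .
\]
For finite sums, Gallagher's mean value estimate \cite[Lemma 1]{Ga} gives
\[
\int_a^1\Big|\sum_\gamma c_\gamma y^{i\gamma}\Big|^2dy
\ll\sum_{j\in\mathbb Z}\Big(\sum_{j<\gamma\le j+1}|c_\gamma|\Big)^2 ,
\]
and the inner sum has $O(\log(|j|+2))$ terms. Using (20) for $Z_1$ and Fatou's
lemma for $Z_2$, we deduce that
\[
\int_a^1|Z_1'(y)|^2dy\ll\frac{U(\log U)^2}{(\log T)^4}\ll T,\qquad
\int_a^1|Z_2(y)|^2dy\ll\frac{(\log U)^2}U\ll\frac1T .
\]
Hence, by Cauchy's inequality,
\[
\int_a^{1-a}|Z_i(y+1/T)-Z_i(y)|^2dy\ll\frac1T\qquad(i=1,2).\tag{22}
\]

The function $Z_0$ does not depend on $T$. If $0<y<1$ and $1/y$ is not an integer,
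then the explicit formula \cite[Chapter IV]{In} reads
\[
Z_0(y)=\sum_{n\le1/y}\frac{\Lambda(n)}n+\log y+C_0+y-\frac12\log\frac{1+y}{1-y},
\]
where $C_0$ is Euler's constant. Thus $Z_0(y+1/T)-Z_0(y)\ll1/T$ for all
$y\in[a,1-a]$ outside a set of measure $O(1/T)$.

We combine this with (21) and (22). Since $H\log(N/H)=N(\log T)/T$, Chebyshev's
inequality shows that the set of $x\in[aN,(1-a)N]$ satisfying the inequality in
Theorem 3 has measure $O_\varepsilon(N/\log T)$. As $a$ may be taken arbitrarily
small, the proof is complete.

\end{document}
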